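\documentclass[11pt,reqno]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,esint,hyperref}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mcl}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\bk}{\bar\kappa}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Sharp Regularity of Minimizing Coulomb Gauges in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold of dimension $m\ge4$, and let $G$ be a compact simply connected Lie group. We show that, in a minimizing Coulomb gauge, any connection on any $G$-bundle over $M$ lies in weak $L^4$, has derivative in weak $L^2$, and has an $(m-4)$-rectifiable singular set of finite measure. The bounds are linear in the Yang--Mills energy and need no smallness assumption. The exponent and the linear growth are optimal.
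\end{abstract}
\tableofcontents

\section{Introduction}
A harmonic map $u$ into a compact Lie group $G$ is a Coulomb gauge for the trivial connection, since its equation reads $d^*(u^{-1}du)=0$. Schoen and Uhlenbeck \cite{SU82,SU84} showed that minimizing maps into $\SU(2)$ are singular only in codimension four. Krantz \cite{Kra26} recently proved this for every compact $G$. Together with the work of Naber and Valtorta \cite{NV17}, his theorem places $u^{-1}du$ in weak $L^4$.

Gauge theory needs such an estimate for connections that are not flat. Uhlenbeck \cite{Uhl82} found controlled Coulomb gauges when the curvature $F$ is small in $L^{m/2}$. Tao and Tian \cite{TT04}, Meyer and Rivi\`ere \cite{MR03}, and Caniato and Rivi\`ere \cite{CR24} obtained them when $F$ is small in a scale invariant Morrey norm.

Much less is known for large curvature. For $\SU(2)$-bundles over four-manifolds, Petrache and Rivi\`ere \cite{PR14} built a global gauge whose weak $L^4$ norm is bounded by a nonlinear function of $\|F\|_{L^2}$. They asked whether it can be taken to be Coulomb. Wang \cite{Wan20} answered this in the same setting by minimizing the $L^2$ norm of the connection form. In dimension five and higher, where the Yang--Mills energy is supercritical, we know of no such estimate for a Coulomb gauge. We prove the following.

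\begin{theorem}\label{mainthm}
Let $M$ be a closed Riemannian manifold of dimension $m\ge4$, and let $G$ be a compact, connected, simply connected Lie group with bi-invariant metric. Let $\omega$ be a connection of class $L^4\cap W^{1,2}$, with curvature $F$, on a principal $G$-bundle over $M$. Then $\omega$ has a minimizing gauge. In every minimizing gauge, the connection form $A$ and the singular set $\Sigma$ satisfy $d^*A=0$ and
\begin{align}\label{mainest}
\|A\|_{L^{4,\infty}}^4+\|\nabla A\|_{L^{2,\infty}}^2+\mcl H^{m-4}(\Sigma)\le C(M,G)\Big(1+\int_M|F|^2\Big).
\end{align}
The set $\Sigma$ is $(m-4)$-rectifiable. If $\omega$ is smooth, then $\Sigma$ is closed and the gauge is smooth off $\Sigma$.
\end{theorem}

The constant does not depend on the bundle. At the end of the paper we check that $L^{4,\infty}$ cannot be replaced by $L^4$, that the growth cannot be sublinear, and that the estimate fails for $\operatorname{U}(1)$ when $m\ge5$.

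One consequence is a compactness theorem in Coulomb gauge on all of $M$, with no concentration set removed. A weak closure theorem in dimension five was proved by slicing in \cite{PR17}.

\begin{corollary}\label{cor}
Let $\omega_i$ be such connections, on arbitrary $G$-bundles over $M$, with bounded Yang--Mills energy. In minimizing gauges a subsequence $A_i$ converges strongly in $L^s$ for $s<4$ and weakly in $W^{1,p}$ for $p<2$. The limit satisfies $d^*A=0$, $A\in L^{4,\infty}$ and $\nabla A\in L^{2,\infty}$, and $F_i\rightharpoonup dA+A\wedge A$ in $L^2$.
\end{corollary}

The main difficulty appears at the endpoint exponent when $m\ge5$. The singular set then has positive dimension, and its measure is controlled by summing the defect in the monotonicity formula over all scales. Curvature enters that formula linearly, while $F\in L^2$ controls only a sum of squares. We correct the density at each scale by subtracting a local Coulomb gauge. The remaining error is a product of the curvature with the failure of $A$ to be a cylindrical cone, and it can be absorbed.

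We first construct nearly flat gauges and prove compactness. We then use Krantz's theorem to count singular cubes, which gives estimates below the endpoint. Sections \ref{monosec} and \ref{packsec} contain the corrected monotonicity formula and the packing estimate that follows from it.

Several ideas come from earlier work. The gluing lemma and the energy bound follow Hardt, Kinderlehrer and Lin \cite{HL87,HKL88}. The first count of singular cubes follows Cheeger and Naber \cite{CN13}. The packing argument is modeled on \cite{NV17}, with a stopping rule for the tilt as in David and Semmes \cite{DS91}. Lemma \ref{weighted} is in the spirit of Simon's nonconcentration estimates \cite{Sim95}.

\textbf{AI Acknowledgement}: This paper was written by an AI system.

\section{Gauge Basics}
Set $k=m-4$ and view $G$ as a group of unitary matrices. A connection is of class $L^4\cap W^{1,2}$ if its forms in smooth trivializations are.

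\begin{definition}[Gauge]
A gauge is a section $\sigma$ of class $W^{1,2}$. Its form is $A=\sigma^{-1}d\sigma+\sigma^{-1}\omega\sigma$ and its energy is $\int|A|^2$. It is \emph{minimizing} if no compactly supported change lowers the energy. Its singular set is
\[
\Sigma=\Big\{x:\limsup_{r\to0}r^{2-m}\textstyle\int_{B_r(x)}|A|^2>0\Big\}.
\]
\end{definition}

Since $G$ is simply connected, the bundle has a Lipschitz section over the two-skeleton of a triangulation. Extending it radially over the higher simplices gives a gauge, and the direct method gives a minimizing one. The variations $\sigma e^{t\zeta}$ show that $d^*A=0$. Also $dA+A\wedge A=F$ in distributions, where $F$ is written in the gauge $\sigma$. If $\sigma=\sigma_0u$ and $\sigma_0$ has form $a$, then
\begin{align}\label{change}
A=u^{-1}du+u^{-1}au,\qquad |du|\le C(|A|+|a|).
\end{align}

Until the last section, $\sigma$ is a minimizing gauge on the unit ball $\Omega\subset\BR^m$. The metric $g$ is $\delta$-close to Euclidean in $C^3$, with $\delta$ small. Balls and cubes are Euclidean. We use the scale invariant quantities
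\[
\theta(x,r)=r^{2-m}\int_{B_r(x)}|A|^2,\qquad \kappa_q(x,r)=\Big(r^{2q-m}\int_{B_r(x)}|F|^q\Big)^{1/q},
\]
\[
\Theta(x,r)=r^{2-m}\int\psi_{x,r}|A|^2,\qquad \psi_{x,r}(y)=\big(1-r^{-2}|y-x|_{g(x)}^2\big)_+ .
\]
A subscript, as in $\Theta_\alpha$, indicates that another form replaces $A$. We write $A(y-x)$ for the value of $A$ at $y$ on the vector $y-x$.

Since $d^*A=0$, we have the standard interior estimates
\begin{align}
|A(y)|&\le C\|A\|_{L^1(B_1)}+C\int_{B_1}|dA|(z)\,|y-z|^{1-m}dz,\label{riesz}\\
\|\nabla A\|_{X(B_{1/2})}&\le C\|A\|_{L^1(B_1)}+C\|dA\|_{X(B_1)}.\label{cz}
\end{align}
Here $y\in B_{1/2}$ is a Lebesgue point, and $X$ is $L^{2,\infty}$ or $L^p$ with $1<p<\infty$.

Suppose $\alpha\in L^3\cap W^{1,3/2}$ and $d\alpha+\alpha\wedge\alpha=0$. Since $\langle\alpha_i,[\alpha_i,\alpha_j]\rangle=0$, the tensor $\langle\alpha_i,\alpha_j\rangle-\frac12|\alpha|^2g_{ij}$ has divergence $\langle\Div\alpha,\alpha_j\rangle$. Testing with $\psi_{x,r}(y)(y-x)$ gives
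\begin{align}\label{mono}
r\partial_r\Theta_\alpha(x,r)={}&4r^{-m}\int_{\{\psi_{x,r}>0\}}|\alpha(y-x)|^2-2r^{2-m}\int\psi_{x,r}\langle\Div\alpha,\alpha(y-x)\rangle\\
&+O\big(\delta r\,\theta_\alpha(x,2r)\big).\notag
\end{align}
For a minimizing harmonic map on a Euclidean ball, this is the usual monotonicity formula, and only the first term is present.

The input from harmonic map theory is the following local form of the main theorem of \cite{Kra26}. It comes from the absence of nonconstant stable cones $\BR^3\to G$, proved there, and the dimension reduction of \cite{SU82}.

\begin{theorem}[Krantz]\label{krantz}
The singular set of a minimizing harmonic map from a ball of $\BR^m$ into $G$ has Hausdorff dimension at most $k$.
\end{theorem}

Such a map $u$ is analytic on its regular set, which is connected. So if $du(\xi)=0$ on an open set for an affine vector field $\xi$, then $du(\xi)=0$ everywhere.

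\section{Gluing Gauges}
\begin{lemma}\label{glue}
Let $f$ be a $W^{1,2}$ map into $G$, and let $0\le\chi\le1$ be Lipschitz. There is a $W^{1,2}$ map $\wt f$ into $G$, equal to $f$ where $\chi=1$ and to $1$ where $\chi=0$, with $|\wt f-1|\le C|f-1|$ and
\[
\int_{\{0<\chi<1\}}|d\wt f|^2\le C\int_{\{0<\chi<1\}}|df|^2+|d\chi|^2|f-1|^2 .
\]
\end{lemma}
\begin{proof}
Since $G$ is simply connected, \cite[Section 6]{HL87} provides singular retractions $\Pi_c$ of a large cube of matrices onto $G$, indexed by $c$ in a small ball. They are uniformly Lipschitz near $G$, and $\sup_z\int|\nabla\Pi_c(z)|^2dc<\infty$. By Fubini's theorem, $\wt f=\Pi_c(\chi f+1-\chi)$ works for some $c$.
\end{proof}

A \emph{reference gauge} of a ball is a gauge of least energy on that ball, with no boundary condition. It is minimizing.

\begin{proposition}\label{reference}
Let $1<q\le2$, and let $a$ be the form of a reference gauge of $B_r(x)$. Then $\theta_a(x,r)\le C\kappa_q(x,\sqrt m\,r)^q$. If $q>\frac{2m}{m+2}$, then also $\theta_a(x,r)\le C\kappa_q(x,\sqrt m\,r)^2$.
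\end{proposition}
\begin{proof}
By approximation we may assume $\omega$ is smooth. For a cube $Q$ of side $\ell$, let $\mcl E(Q)$ be the least energy of a gauge on $Q$, and let $\kappa(Q)=\ell^{2-m}\int_Q|F|$. Cover $Q$ by $n^m$ cubes $Q_i\subset Q$ of side $h=3\ell/(2n+1)$, arranged so that consecutive cubes overlap by one third. We claim that
\begin{align}\label{recursion}
\mcl E(Q)\le C_0\sum_i\mcl E(Q_i)+C(n)\,\ell^{m-2}\min(1,\kappa(Q))^2,
\end{align}
with $C_0$ independent of $n$.

In the radial gauge centered at $z\in Q$, the form is bounded at $y$ by $C\ell\int_0^1|F|(z+t(y-z))\,dt$. Averaging in $z$ gives a smooth trivialization in which $\int_Q|\omega|\le C\ell\int_Q|F|$. We work in it. Let $\sigma_i$ attain $\mcl E(Q_i)$. By \eqref{change} and the Poincar\'e inequality, after multiplying $\sigma_i$ by a constant,
\begin{align}\label{closeness}
h^{m-2}\Big(\fint_{Q_i}|\sigma_i-1|\Big)^2\le C\mcl E(Q_i)+C(n)\,\ell^{m-2}\min(1,\kappa(Q))^2 .
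\end{align}

Now merge the $\sigma_i$ one coordinate direction at a time. At each of the $m$ stages, consecutive gauges $\sigma'$ and $\sigma''$ overlap in a slab of width $h/3$. There we use $\sigma'\wt f$, where $f=(\sigma')^{-1}\sigma''$. Tile the slabs by cubes $D$ of side $h/3$. By Lemma \ref{glue} and the Poincar\'e inequality, the new energy is at most $C$ times the old energy plus $Ch^{m-2}\sum_D(\fint_D|f-1|)^2$. At every stage, each gauge differs from $1$ pointwise by at most $C\sum_i|\sigma_i-1|\mathbf 1_{Q_i}$. Hence \eqref{closeness} gives \eqref{recursion}.

Iterate \eqref{recursion} with $\ell=1$. The cubes of step $j$ have side $h^j$ and overlap at most $2^{mj}$ times. Using $\min(1,\kappa)^2\le\kappa^q$, their curvature terms total at most $C(n)(2^mC_0h^{2q-2})^j\|F\|_{L^q}^q$. Using $\kappa^2$ instead, they total at most $C(n)(4^mC_0h^{m+2-2m/q})^j\|F\|_{L^q}^2$. For large $n$, the relevant series converges. By the radial gauge, the remainder is $O((2^mC_0h^2)^j)$, which tends to zero.
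\end{proof}

\section{Compactness and $\epsilon$-Regularity}
Fix $1<q<2$. Write $\sigma=\sigma_0u$, where $\sigma_0$ is a reference gauge of $B_r(x)$. For $c\in G$ and $r/2\le s<t\le r$, use Lemma \ref{glue} to join $\sigma_0c$ on $B_s$ to $\sigma$ outside $B_t$. Minimality gives
\[
\int_{B_s}|A|^2\le C\int_{B_t\setminus B_s}|A|^2+C\int_{B_r}|a|^2+\frac{C}{(t-s)^2}\int_{B_r}|u-c|^2 .
\]
Hole filling and the usual iteration remove the first term on the right. Since $G$ is bounded, and by the Sobolev--Poincar\'e inequality with $s_0=\frac{2m}{m+2}$, we obtain
\begin{align}
\theta(x,r/2)&\le C+C\kappa_q(x,\sqrt m\,r)^q,\label{universal}\\
\theta(x,r/2)&\le C\Big(r^{s_0-m}\int_{B_r(x)}|A|^{s_0}\Big)^{2/s_0}+C\kappa_q(x,\sqrt m\,r)^q.\label{revholder}
\end{align}

\begin{lemma}\label{compact}
Let $A_i$ be the forms of minimizing gauges on $B_{4\sqrt mR}$. Suppose $\|F_i\|_{L^q}\to0$ and the metrics tend to the Euclidean one. Then a subsequence converges in $L^2(B_R)$ to $u^{-1}du$, where $u$ is a minimizing harmonic map.
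\end{lemma}
\begin{proof}
The forms of the reference gauges of $B_{4R}$ tend to zero in $L^2$. By \eqref{universal}, the maps $u_i$ of \eqref{change} subconverge weakly in $W^{1,2}(B_{2R})$ to some $u$. Let $v$ agree with $u$ outside $B_s$, where $s<2R$. Given $\epsilon>0$, pass to a subsequence and choose an annulus outside $B_s$, with outer radius $t<2R$, on which $u$ and all $u_i$ have energy at most $\epsilon$. Lemma \ref{glue} joins $v$ to $u_i$ across it with energy at most $C\epsilon+o(1)$. Hence $\limsup\int_{B_t}|du_i|^2\le\int_{B_t}|dv|^2+C\epsilon$. So $u$ is minimizing, and taking $v=u$ gives strong convergence.
\end{proof}

\begin{lemma}\label{decay}
There are $\eta_0,\delta_0,t\in(0,1)$ such that $\theta(x,r)\le\eta_0$ and $\kappa_q(x,r)\le1$ imply
\[
\theta(x,tr)\le t^{3/2}\theta(x,r)+C\kappa_q(x,r)^q .
\]
If in addition $x$ is a Lebesgue point and $\kappa_q(x,s)\le\delta_0(s/r)^2$ for all $s\le r$, then $|A(x)|\le C/r$.
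\end{lemma}
\begin{proof}
Take $r=1$, and write $\theta$ and $\kappa$ for the values at that scale. By \eqref{riesz}, on $B_{1/2}(x)$ we have $|A|\le C\theta^{1/2}+f$, with $\|f\|_{L^1}\le C(\theta+\kappa)$ and $\|f\|_{L^2}\le C\theta^{1/2}$. Interpolate and apply \eqref{revholder} at radius $2t$:
\[
\theta(x,t)\le Ct^2\theta+C(t)\big((\theta+\kappa)^{4/m}\theta^{1-2/m}+\kappa^q\big).
\]
Choose $t$ small, use Young's inequality, and then choose $\eta_0$ small. This proves the first claim. Under the additional hypothesis, iteration gives $\theta(x,s)\le Cs^{3/2}$. Then the Riesz potential of $|F|+|A|^2$ in \eqref{riesz} is bounded at $x$.
\end{proof}

\begin{lemma}\label{threevar}
Let $u:B_1\to G$ be a minimizing harmonic map. Suppose $du$ vanishes on a $k$-dimensional subspace $V$ and on a field $v+ty^\perp$. Here $v\perp V$ is a unit vector, $|t|\le1$, and $y^\perp$ is the component of $y$ normal to $V$. Then $|du|\le C$ on $B_{1/2}$.
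\end{lemma}
\begin{proof}
The singular set is invariant under $k+1$ independent commuting fields, so it is empty by Theorem \ref{krantz}. By \eqref{universal} and Lemma \ref{compact}, these maps form a compact family in $W^{1,2}_{\rm loc}$. Lemma \ref{decay} then makes the bound uniform.
\end{proof}

\section{Singular Cubes}\label{cubesec}
Fix $\eta>0$ so that $\Theta(x,r)\le\eta$ implies $\theta(x,r/2)\le\eta_0$. We will fix a large $\Lambda_1$ in Lemma \ref{basic}, and we let $\Lambda$ be a large dimensional multiple of $\Lambda_1$. The parameter $\delta$ is chosen after these.

A closed dyadic cube $Q$ has center $x_Q$ and side $r_Q$, and we write $B_Q^\lambda=B_{\lambda r_Q}(x_Q)$. We call $Q$ \emph{admissible} if $B_Q^{\Lambda^4}\subset\Omega$. All cubes below lie in or near an admissible cube.

\begin{definition}[Heavy, Singular and Regular Cubes]
A cube $Q$ is \emph{heavy} if $\kappa_q(x_Q,\Lambda^2r_Q)>\delta$. A cube that is not heavy is \emph{singular} if $\Theta(x,r_Q)>\eta$ for some $x\in Q$, and \emph{regular} otherwise.
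\end{definition}

If $Q$ is not heavy, then $\theta(x_Q,10\Lambda r_Q)\le C$ by \eqref{universal}. Define
\[
\mcl M(y)=\sup_{s>0}\Big(s^{-m}\int_{B_s(y)\cap\Omega}|F|^q\Big)^{1/q},\qquad \|f\|_Q^2=r_Q^{2-m}\int_{B_Q^{\Lambda_1}}|f|^2 .
\]
On a heavy cube, $\mcl M\ge c\delta r_Q^{-2}$.

To argue \emph{by compactness} will mean the following. Take counterexamples with $\delta\to0$, rescale them to $x_Q=0$ and $r_Q=1$, and use Lemma \ref{compact} to pass to a minimizing map $u$ on $B_{10\Lambda}$. We write $\pi_L$ for the nearest point projection onto an affine plane $L$.

\begin{lemma}\label{basic}
There are $\Lambda_1$ and $c_0>0$ such that the following hold for small $\delta$.
\begin{enumerate}
\item[(a)] The parent of a singular cube is singular or heavy.
\item[(b)] If $Q$ is regular, then $|A(y)|\le C/r_Q$ for a.e.\ $y\in Q$ with $\mcl M(y)\le\delta_0r_Q^{-2}$.
\item[(c)] Let $Q$ be singular, and let $V$ be a $k$-dimensional subspace with $\|A(e)\|_Q\le c_0$ for all unit $e\in V$. Then $\|A(v)\|_Q\ge c_0|v|$ for all $v\perp V$. Also $\|A(y-\pi_Ly)\|_Q\ge c_0\dist(x_Q,L)$ for every translate $L$ of $V$ with $\dist(x_Q,L)\ge\Lambda_1r_Q$.
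\end{enumerate}
\end{lemma}
\begin{proof}
If (a) fails, compactness gives $u$ and $x$ with $\Theta(x,1)\le\eta\le\Theta(x,1/2)$. By \eqref{mono}, $u$ is a nonconstant cone about $x$ with $\theta\le\eta_0$. This contradicts Lemma \ref{decay}. Part (b) follows directly from that lemma. If (c) fails for all $c_0$, the limit satisfies the hypotheses of Lemma \ref{threevar} on $B_{\Lambda_1}$, after rescaling. Then $\Theta(x,1)\le C\Lambda_1^{-2}$ on $Q$, which is less than $\eta$ for large $\Lambda_1$.
\end{proof}

We next measure how far $A$ is from a cylindrical cone. For a singular cube $Q$, set
\[
w(Q)^2=\min_L\ r_Q^{-m}\int_{B_Q^\Lambda}r_Q^2\sum_{i=1}^k|A(e_i)|^2+|A(y-\pi_Ly)|^2 .
\]
Here $L$ ranges over the $k$-planes meeting the closure of $B_Q^\Lambda$, and the $e_i$ are an orthonormal basis of directions of $L$. Let $L_Q$ attain the minimum. Also set
\[
E(Q)=\sup\{\Theta(x,r_Q):x\in B_Q^{\Lambda/2}\}.
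\]
Both $w(Q)$ and $E(Q)$ are bounded by a constant. Given $x\in\BR^m$, let $L=L_Q$ and $v=\pi_Lx-x$. Since $y-x=(y-\pi_Ly)+(\pi_Ly-\pi_Lx)+v$, we have
\begin{align}\label{split}
\int_{B_Q^\Lambda}|A(y-x)-A(v)|^2\le Cr_Q^{m-2}w(Q)^2\big(r_Q+|x-x_Q|\big)^2 .
\end{align}

\begin{lemma}\label{planes}
There is $w_0>0$ with the following property. Let $Q$ and $Q'$ be singular, with $r_{Q'}\in\{r_Q,r_Q/2\}$, $x_{Q'}\in B_Q^{\Lambda/2}$ and $w(Q)\le w_0$. Then $\dist(x_{Q'},L_Q)\le\Lambda_1r_Q$, and $L_{Q'}\cap B_{Q'}^\Lambda$ lies within $C(w(Q)+w(Q'))r_Q$ of $L_Q$.
\end{lemma}
\begin{proof}
For small $w_0$, Lemma \ref{basic}(c) applies to $Q'$ with $V$ parallel to $L_Q$. This gives the first claim. For $x\in L_{Q'}\cap B^\Lambda_{Q'}$, use \eqref{split} for both cubes. It yields $\|A(v)\|_{Q'}\le C(w(Q)+w(Q'))r_Q$ for $v=\pi_{L_Q}x-x$. Now apply Lemma \ref{basic}(c) again.
\end{proof}

\begin{lemma}\label{splitting}
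There is $C_1=C_1(m,\Lambda)$ such that the following hold for singular $Q$.
\begin{enumerate}
\item[(a)] Given $\zeta>0$, if $w(Q)$ and $\delta$ are small, then $\Theta(x,r_Q)\ge E(Q)-\zeta$ for all $x\in L_Q\cap B_Q^{\Lambda/2}$.
\item[(b)] Given $\rho=2^{-n}$ and $\nu>0$, there is $\mu>0$ such that the following holds for each $\epsilon>0$ and small $\delta$. All singular $Q'\subset Q$ of side $\rho r_Q$ have $E(Q')\le E(Q)+\epsilon$. At most $C_1\rho^{-k}$ of them have $E(Q')>E(Q)-\mu$, and at most $C_1\rho^{1-k}$ do if $w(Q)>\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by compactness. In (a), the limit is a cone with vertex $x$, and it extends to $\BR^m$. Then $\Theta(x',1)\le\lim_{R\to\infty}\Theta(x',R)=\Theta(x,1)$ for every $x'$.

The first claim of (b) is monotonicity in the limit. For the others, let $\mu\to0$ as well. Each counted cube $Q'$ gives a point $x$ in the closure of $B_{Q'}^{\Lambda/2}$ with $\Theta(x,\rho)\ge\Theta(x,1)$. So the nonconstant map $u$ is homogeneous about each of these points. Their affine span is therefore singular, and it has dimension at most $k$ by Theorem \ref{krantz}. If the dimension equals $k$, then $w(Q)\to0$. Finally, at most $C_1\rho^{-d}$ of the balls $B_{Q'}^\Lambda$ meet a given $d$-plane.
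\end{proof}

We say a singular cube $Q'\subset Q$ is \emph{joined} to $Q$ if every dyadic cube between them, including $Q$, is singular.

\begin{lemma}\label{count}
Let $\gamma>0$. For small $\delta$, at most $C_\gamma2^{j(k+\gamma)}$ cubes of side $2^{-j}r_Q$ are joined to $Q$. The constant $C_\gamma$ is independent of $\delta$.
\end{lemma}
\begin{proof}
In Lemma \ref{splitting}(b), choose $\rho$ with $4C_1\rho^\gamma\le1$. Then choose $K$ with $\rho^{-4}e^{-K\mu}\le\frac12$, and take $\epsilon=1/(2K)$. We get $\sum_{Q'}e^{KE(Q')}r_{Q'}^{k+\gamma}\le e^{KE(Q)}r_Q^{k+\gamma}$. Iterate, and recall that $E$ is bounded.
\end{proof}

Inside a given top cube, a \emph{root} is a singular cube that is either the top cube or the child of a heavy cube. By Lemma \ref{basic}(a), every singular cube is joined to exactly one root.

\section{Estimates Below the Endpoint}
\begin{proposition}\label{subcritical}
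For $1<p<2$ and small $\delta$,
\[
r^{2p-m}\int_{B_r(x)}|A|^{2p}\le C\big(\theta(x,2r)+\kappa_p(x,2r)^p\big).
\]
\end{proposition}
\begin{proof}
Rescale $B_{2r}(x)$ to $\Omega$, and cover $B_{1/2}$ by admissible top cubes of a fixed size. Take $1<q<p$ and $\gamma<4-2p$. Let $V_j$ be the total volume of the singular cubes of side $2^{-j}$, and let $V_j'$ be that of the roots of this side. Lemma \ref{count} gives $V_j\le C\sum_{i\le j}2^{-(4-\gamma)(j-i)}V_i'$.

The singular top cubes have volume at most $C\theta(0,1)$. In later generations, $V_j'\le|\{\mcl M>c4^j\}|$. By Lemma \ref{basic}(b),
\begin{align}\label{level}
|\{|A|>C2^j\}|\le V_j+|\{\mcl M>c4^j\}|
\end{align}
within the top cubes. Multiply by $4^{jp}$, sum over $j$, and use $\int\mcl M^p\le C\int|F|^p$. The set where $|A|$ is bounded by a constant contributes at most $C\theta(0,1)$.
\end{proof}

By \eqref{cz}, the form of any minimizing gauge is therefore locally in $L^3\cap W^{1,3/2}$.

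\section{A Monotonicity Formula with Quadratic Errors}\label{monosec}
From now on, fix $\frac{2m}{m+1}<q<p<2$ and $\gamma=\frac14$. In particular $q>\frac32$, and $W^{1,p}\subset L^{p'}$. For a singular cube $Q$, let $U_Q$ be the union of the cubes of side $r_Q$ that meet $B_Q^\Lambda$. Set
\[
\bk(Q)=\kappa_p(x_Q,\Lambda^3r_Q),\qquad W(x,r)=r^{-m}\int_{B_{4\Lambda r}(x)}|A(y-x)|^2,
\]
\[
\wt w(Q)^2=\sum_{P\subset U_Q\text{ singular},\ r_P\le r_Q}(r_P/r_Q)^{k+1}w(P)^2 .
\]

When we rescale to $r_Q=1$, we form $\mcl M$ using only the ball $B_Q^{\Lambda^3}$. Let $H$ be the union of the heavy cubes of side at most $1$ in $U_Q$. For $y\in U_Q\setminus H$, let $\varrho(y)\le1$ be the side of the largest regular cube containing $y$. It is defined a.e.\ by Lemma \ref{count}. All smaller cubes containing $y$ are regular too, so Lemma \ref{basic}(b) gives
\begin{align}\label{pointwise}
|A|\le C\big(\varrho^{-1}+\mcl M^{1/2}\big)\quad\text{a.e.\ on }U_Q\setminus H .
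\end{align}

The next lemma shows that $A(y-x)$ does not concentrate near the singular cubes.

\begin{lemma}\label{weighted}
If $r_Q=1$ and $x\in B_Q^{\Lambda/2}$, then
\[
\int_{U_Q\setminus H}\varrho^{-1}|A(y-x)|^2\le C\big(W(x,1)+\wt w(Q)^2\big).
\]
\end{lemma}
\begin{proof}
Fix a large $n$. Let $\mcl C_i$ be the set of cubes of side $2^{-ni}$ that are joined to a unit cube of $U_Q$. Put $J_P=\int_{B_P^\Lambda}|A(y-x)|^2$ and $J_i=\sum_{P\in\mcl C_i}J_P$. The integral in question is at most $CW(x,1)+C(n)\sum_i2^{ni}J_i$, and $J_0\le CW(x,1)$.

Let $P\in\mcl C_i$, and let $P'$ run over its descendants in $\mcl C_{i+1}$. The balls $B^\Lambda_{P'}$ lie in $B_P^\Lambda$ and have bounded overlap. If $w(P)>w_0$, then $\sum J_{P'}\le Cr_P^{m-2}\le Cr_P^{m-2}w(P)^2$.

Otherwise, put $v=\pi_{L_P}x-x$. Lemma \ref{basic}(c) and \eqref{split} give
\[
|v|^2r_P^{m-2}\le CJ_P+Cr_P^{m-2}w(P)^2 .
\]
Using \eqref{split} once more, and then Lemma \ref{count},
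\[
\sum J_{P'}\le C|v|^2\sum r_{P'}^{m-2}+Cr_P^{m-2}w(P)^2\le C2^{-n(2-\gamma)}J_P+Cr_P^{m-2}w(P)^2 .
\]
The constants do not depend on $n$. So for large $n$ we have $J_{i+1}\le2^{-n-1}J_i+C\sum_{\mcl C_i}r_P^{m-2}w(P)^2$. Multiply by $2^{n(i+1)}$ and sum, noting that $m-3=k+1$.
\end{proof}

Fix $n_0$ with $12\Lambda\le2^{n_0}$.

\begin{proposition}\label{branch}
There is $c>0$ with the following property. Let $\epsilon>0$ and let $\delta$ be small. For every $\tau>0$ there is $C_\tau$ such that, with
\[
e(Q)=\tau\wt w(Q)^2+C_\tau\bk(Q)^2,
\]
every chain $Q_0\supset\dots\supset Q_n$ of admissible singular cubes with sides $r_j=2^{-j}r_0$ satisfies
\[
\Theta(x,r_n)+c\sum_{j=n_0}^nW(x,r_j)\le\Theta(x,r_0)+\epsilon+\sum_{j<n}e(Q_j)\qquad\text{for }x\in B_{Q_n}^{\Lambda/2}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the corrected density.} For singular $Q$, let $\sigma_Q$ be a reference gauge of $B_Q^{10\Lambda}$, with form $a$. Write
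\[
\sigma=\sigma_Qu,\qquad b=u^{-1}au,\qquad \alpha=u^{-1}du=A-b,\qquad \vartheta(x,Q)=\Theta_\alpha(x,r_Q).
\]
By Proposition \ref{reference}, $|\vartheta(x,Q)-\Theta(x,r_Q)|\le C\delta^{1/2}$. Let $Q'$ be a singular child of $Q$, let $x\in B_{Q'}^{\Lambda/2}$, and write $r=r_Q$ and $\bk=\bk(Q)$. We will show that
\begin{align}\label{onestep}
\vartheta(x,Q')+2cW(x,2^{-n_0}r)\le\vartheta(x,Q)+C_\delta\,\bk\big(\bk+W(x,r)^{1/2}+\wt w(Q)\big)+C\delta r .
\end{align}
The proposition follows by summing along the chain and using Young's inequality. Indeed, the terms $W(x,r_j)$ with $j\ge n_0$ are absorbed on the left. The first $n_0$ of them are bounded, so they contribute at most $\epsilon/2$ if their coefficient is small.

The left side of \eqref{onestep} is bounded, so we may assume $\bk\le1$. Rescale to $r=1$. Below, integrals are over $B_2(x)$, constants may depend on $\delta$, and we omit the errors $O(\delta r)$ that come from the metric.

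\emph{Step 2: bounds on the reference gauge.} Propositions \ref{reference} and \ref{subcritical}, together with \eqref{cz}, give
\begin{align}\label{abounds}
\|a\|_{L^{2p}}^2+\|a\|_{W^{1,p}}+\|a\|_{L^{p'}}\le C\bk,\qquad \int|a|^3\le\|a\|_{L^{p'}}\|a\|_{L^{2p}}^2\le C\bk^2 .
\end{align}
The same holds for the form $a'$ of $\sigma_{Q'}$.

Let $P$ run over the maximal cubes of $H$. Each has side $1$ or a parent that is not heavy. So \eqref{universal} and Proposition \ref{subcritical} give $\int_P|A|^3\le Cr_P^{m-3}$. Also $\sum r_P^{m-2p}\le C\int_{U_Q}\mcl M^p\le C\bk^p$. Since $p(m-3)\ge2(m-2p)$, we get
\begin{align}\label{heavy}
\int_H(1+|A|^3)\le C\sum r_P^{m-3}\le C\Big(\sum r_P^{m-2p}\Big)^{\frac{m-3}{m-2p}}\le C\bk^2 .
\end{align}

By \eqref{universal}, the measure $|A|\,dy$ restricted to $U_Q\setminus H$ gives mass at most $Cs^{m-1}$ to every ball of radius $s$. The trace inequality of Meyers and Ziemer \cite{MZ77} for such measures says that
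\begin{align}\label{trace}
\int_{B_2(x)\setminus H}|f||A|\le C\|f\|_{W^{1,1}(B_2(x))} .
\end{align}
Take $f=|a|^2$ and $f=|a'|^2$, and use \eqref{abounds} and \eqref{heavy}. This gives
\begin{align}\label{aaA}
\int(|a|^2+|a'|^2)|A|\le C\bk^2 .
\end{align}

\emph{Step 3: changing the scale.} The form $\alpha$ is flat and lies in $L^3\cap W^{1,3/2}$. Both $A$ and $a$ are divergence free, so $\Div\alpha=\sum_i[A_i,b_i]$. Integrate \eqref{mono} from $1/2$ to $1$ and use \eqref{aaA}:
\[
\Theta_\alpha(x,\tfrac12)+2cW(x,2^{-n_0})\le\vartheta(x,Q)+C\bk^2+C\int|a||A||A(y-x)| .
\]
We split the last integral using \eqref{pointwise}. On $H$ it is at most $C\bk^2$, by \eqref{abounds} and \eqref{heavy}. Where $|A|\le C\mcl M^{1/2}$, it is at most $C\|a\|_{L^{p'}}\|\mcl M\|_{L^p}\le C\bk^2$. On the remaining set $|A|\le C/\varrho$. There \eqref{aaA} and Lemma \ref{weighted} bound it by
\[
C\Big(\int|a|^2|A|\Big)^{1/2}\Big(\int_{U_Q\setminus H}\varrho^{-1}|A(y-x)|^2\Big)^{1/2}\le C\bk\big(W(x,1)^{1/2}+\wt w(Q)\big).
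\]

\emph{Step 4: changing the reference gauge.} Let $h=\sigma_Q^{-1}\sigma_{Q'}$, and use primes for the objects attached to $Q'$. Then $|dh|\le C(|a|+|a'|)$ and $b'-b=u^{-1}(dh\,h^{-1})u$. Multiplying $\sigma_{Q'}$ by a constant does not change $b'$, so we may assume $\|h-1\|_{W^{1,2}}\le C\bk$. With $\psi=\psi_{x,1/2}$,
\[
|\vartheta(x,Q')-\Theta_\alpha(x,\tfrac12)|\le C\Big|\int\psi\langle A,b'-b\rangle\Big|+C\bk^2 .
\]
Let $\xi$ be a linear projection of $h-1$ onto the Lie algebra. Then $|d\xi-dh\,h^{-1}|\le C|h-1||dh|$. Put $\wt\xi=u^{-1}\xi u$ and test $d^*A=0$ with $\psi\wt\xi$. We have $d\wt\xi=u^{-1}d\xi\,u+[\wt\xi,A-b]$, and $[\wt\xi,A]$ is orthogonal to $A$. Since $\nabla\psi$ is radial, it follows that
\[
\Big|\int\psi\langle A,b'-b\rangle\Big|\le C\int|A(y-x)||h-1|+C\int|A||h-1|(|a|+|a'|).
\]
The first term is at most $C\bk W(x,1)^{1/2}$. By \eqref{heavy} and \eqref{trace}, $\int|A||h-1|^2\le C\bk^2$. So \eqref{aaA} bounds the second term by $C\bk^2$. Steps 3 and 4 together prove \eqref{onestep}.
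\end{proof}

\section{Packing the Singular Cubes}\label{packsec}
For an admissible cube $R_0$, let $\mcl F_J$ be the set of singular cubes in $R_0$ of side at least $2^{-J}$. Define
\[
S_J(R_0)=\sum_{Q\in\mcl F_J}w(Q)^2r_Q^k+\max_{j\le J}\sum_{Q\in\mcl F_J,\ r_Q=2^{-j}}r_Q^k .
\]

\begin{proposition}\label{packing}
For suitable $\epsilon$ and $\delta$, there is $C$, independent of $\tau$ and $J$, such that
\[
S_J(R_0)\le C\sum_{R\text{ root}}r_R^k+C\sum_{Q\in\mcl F_J}e(Q)r_Q^k .
\]
\end{proposition}
\begin{proof}
We ignore all cubes of side less than $2^{-J}$. The constants $\lambda,\zeta,\nu,\rho,\mu,K,\epsilon,\delta$ are chosen in this order. We require that $\nu,\mu,\epsilon\le\zeta$, that $\nu\le w_0$, and that $e^{2K\epsilon}\le2$. We also require that Lemma \ref{splitting}(a) hold with error $\zeta$ whenever $w(Q)\le\nu$. Give each singular cube the weight
\[
\Phi(Q)=e^{KE(Q)}r_Q^k\ \text{ if }w(Q)\le\nu,\qquad \Phi(Q)=\lambda e^{KE(Q)}r_Q^k\ \text{ if }w(Q)>\nu .
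\]

We partition $\mcl F_J$ into regions. Each region has a largest cube $R$, called its \emph{top}, and a set of \emph{successors}, which are the tops of the next regions. We start from the roots. We will show that each region contributes at most $Cr_R^k$ to $S_J$, and that
\begin{align}\label{halving}
\sum_{Q\text{ successor}}\Phi(Q)\le\tfrac12\Phi(R)+C\sum_{Q\text{ in the region}}e(Q)r_Q^k .
\end{align}
Since $\Phi(Q)$ is comparable to $r_Q^k$, summing \eqref{halving} over the regions gives
\begin{align}\label{tops}
\sum_{R\text{ top}}r_R^k\le C\sum_{R\text{ root}}r_R^k+C\sum_{Q\in\mcl F_J}e(Q)r_Q^k,
\end{align}
and the proposition follows.

\emph{Tops with $w(R)>\nu$.} The region consists of the cubes joined to $R$ of side greater than $\rho r_R$. The successors are those of side $\rho r_R$. By Lemma \ref{splitting}(b), their total weight is at most $\lambda^{-1}(2C_1\rho+\rho^{-4}e^{-K\mu})\Phi(R)$. This is at most $\frac12\Phi(R)$ for small $\rho$ and large $K$.

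\emph{Tops with $w(R)\le\nu$.} Rescale to $r_R=1$. Choose a coordinate $k$-plane over which $L_R$ is a graph of slope at most $C(m)$. The cube $R$ projects to a cube $I_0$ of this plane. For a dyadic cube $I\subset I_0$, the \emph{stack} $\mcl S(I)$ is the set of cubes that are joined to $R$ and project onto $I$. When $k=0$, there is one $I$ in each generation, $|I|=1$, and statements about slopes are void.

Declare $I_0$ good, with $Q_{I_0}=R$. A child $I$ of a good cube $\hat I$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] $\sum_{I'\supsetneq I}\sum_{Q\in\mcl S(I')}e(Q)\le\epsilon$.
\item[(G2)] The slopes of $L_{Q_{\hat I}}$ and $L_R$ differ by at most $1$.
\item[(G3)] Some $Q_I\in\mcl S(I)$ has $w(Q_I)\le\nu$ and $E(Q_I)>E(R)-\mu$.
\end{enumerate}
The region is the union of the stacks of the good cubes. Call $I$ \emph{stopped} if it is a child of a good cube but is not good. The successors are the cubes in the stacks of stopped cubes. Write $w_I=w(Q_I)$.

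\emph{Step 1: geometry of the stacks.} We claim that for good $I$, the plane $L_{Q_I}$ is the graph of an affine map $\ell_I$ of slope at most $C(m)$, and the centers of $\mcl S(I)$ lie within $\Lambda_1r_I$ of it. We also claim that
\begin{align}\label{coherent}
|\ell_I-\ell_{I'}|\le C(w_I+w_{I'})r_I\quad\text{on }I\cup I',
\end{align}
whenever $I'$ is a good child of $I$, or a good cube of the same size touching $I$.

Suppose this holds in one generation. Then the stacks of equal or touching children, of side $r$, lie within $C(m)\Lambda_1r$ of each other and of their parents' stacks. Since $\Lambda$ is a large multiple of $\Lambda_1$, Lemma \ref{planes} applies. With (G2) and $\nu$ small, it gives the claims in the next generation.

In particular, the stack of a good or stopped cube has at most $C_2=C_2(m,\Lambda_1)$ elements. So in each generation, the region has $\sum r_Q^k\le C_2$.

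\emph{Step 2: summing the flatness.} For $z\in I_0$, let $I(z)$ be the smallest good cube containing $z$, and put $x(z)=(z,\ell_{I(z)}(z))$. By Step 1, $x(z)\in B_Q^{\Lambda/2}$ whenever $Q\in\mcl S(I)$ and $I\ni z$ is good. Apply Proposition \ref{branch} from $R$ down to $Q_{I(z)}$. By (G1), (G3) and Lemma \ref{splitting}(a),
\begin{align}\label{pinched}
c\sum_{j\ge n_0,\ 2^{-j}\ge r_{I(z)}}W(x(z),2^{-j})\le2\epsilon+\mu+\zeta\le4\zeta .
\end{align}

Let $I$ be good and $Q\in\mcl S(I)$. Choose $z_0,\dots,z_k\in I$ near a vertex of $I$ and its $k$ neighboring vertices, such that each $W(x(z_i),r_I)$ is at most $C$ times its average over $I$. Let $L$ be the plane through the points $x(z_i)$. On $B_Q^\Lambda$, the fields $y-\pi_Ly$ and $r_Ie_i$ are combinations of the fields $y-x(z_i)$ with bounded coefficients. Hence
\[
w(Q)^2\le C\fint_IW(x(z),r_I)\,dz .
\]
Integrate \eqref{pinched} in $z$. In the first $n_0$ generations, use $w_I\le\nu$ and $w(Q)\le C$. We obtain
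\begin{align}\label{flat}
\sum_{I\text{ good}}w_I^2|I|\le C\zeta,\qquad\sum_{Q\text{ in the region}}w(Q)^2r_Q^k\le C .
\end{align}

\emph{Step 3: the tilt.} We show that every family $\mcl A$ of nonoverlapping good cubes satisfies
\begin{align}\label{tilt}
\sum_{I\in\mcl A}|\nabla\ell_I-\nabla\ell_{I_0}|^2|I|\le C\sum_{I\text{ good}}w_I^2|I| .
\end{align}
By Fubini's theorem, it suffices to prove this for one partial derivative along a generic line in that coordinate direction. So we treat the good cubes as intervals.

Put $f(t)=\ell_P(t)$, where $P$ is a smallest closed good interval containing $t$. Let $D_I$ be the difference quotient of $f$ between the endpoints of $I$. The $D_I$ form a dyadic martingale. If $t$ lies in a good interval $I$, then \eqref{coherent} gives $|f(t)-\ell_I(t)|\le C\sum w_Pr_P$, summed over the good $P\ni t$ with $r_P\le r_I$. Therefore, if $I'$ is $I$ or a child of $I$,
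\[
|D_{I'}-\ell_I'|\le\hat w_I:=C\sum_Pw_P\,r_P/r_I .
\]
Here $P$ runs over the good intervals with $r_P\le r_I$ that contain an endpoint or the midpoint of $I$.

There are boundedly many such $P$ in each generation, so Cauchy--Schwarz gives $\hat w_I^2r_I\le C\sum_Pw_P^2r_P(r_P/r_I)^{1/2}$. Hence $\sum\hat w_I^2r_I\le C\sum w_I^2r_I$. Orthogonality of the martingale differences gives $\sum_{\mcl A}|D_I-D_{I_0}|^2r_I\le C\sum\hat w_I^2r_I$. This proves \eqref{tilt}.

\emph{Step 4: the successors.} The stopped cubes do not overlap. Those that fail (G1) have total measure at most $\epsilon^{-1}\sum e(Q)r_Q^k$, summed over the region. Their stacks give the last term of \eqref{halving}.

For the other stopped cubes, Proposition \ref{branch} gives $E(Q)\le E(R)+2\epsilon$ throughout the stack. The parents of the cubes that fail (G2) have no good children, so they do not overlap. By \eqref{flat} and \eqref{tilt}, they have total measure at most $C_3\zeta$, where $C_3=C_3(m,G)$. If (G3) fails, then each cube of the stack has $w(Q)>\nu$ or $E(Q)\le E(R)-\mu$. So these successors have total weight at most
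\[
C_2\big(2C_3\zeta+2\lambda+e^{-K\mu}\big)\Phi(R).
\]
Take $\lambda=1/(10C_2)$, $C_3\zeta\le\lambda$ and $e^{-K\mu}\le\lambda$. This gives \eqref{halving}.
\end{proof}

\section{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{mainthm}]
We can cover $M$ by finitely many admissible cubes in rescaled charts with $\delta$-flat metrics. So it suffices to work in one chart. Put $N=1+\int_\Omega|F|^2$.

\emph{The curvature terms.} Since $q<2$, in any admissible cube we have
\[
\sum_{R\text{ root}}r_R^k\le1+C\sum_{Q\text{ heavy}}r_Q^k\le1+C\sum_j16^j|\{\mcl M>c4^j\}|\le CN .
\]
Next we bound $\sum\bk(Q)^2r_Q^k$ over the singular cubes. There is $\eta_1>0$ such that $\theta(y,2\sqrt m\,r_Q)\ge\eta_1$ at all points $y$ of a singular cube $Q$. Put $s(y)=\inf\{s:\theta(y,s)\ge\eta_1\}$. By \eqref{universal} and the weak type maximal inequality, there is $D_Q\subset Q$ with $|D_Q|\ge|Q|/2$ on which $\theta(y,s)\le C(s/r_Q)^2$ for all $s\le r_Q$. On $D_Q$, the function $s(y)$ is comparable to $r_Q$. So the sets $D_Q$ have bounded overlap. Let $\mcl M_p$ be defined like $\mcl M$, with exponent $p<2$. Then
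\[
\sum_Q\bk(Q)^2r_Q^k\le C\sum_Q\int_{D_Q}\mcl M_p^2\le CN .
\]

\emph{Absorbing the flatness.} Let $R$ be admissible and let $R'$ be a child of $R$. The cubes $R''$ that make up $U_{R'}$ are admissible. Exchanging the order of summation gives
\[
\sum_{Q\subset R',\ r_Q\ge2^{-J}}\wt w(Q)^2r_Q^k\le C\sum_{P\subset U_{R'}}w(P)^2r_P^k\min(1,2^Jr_P)\le C\sum_{R''}\sum_{i\ge0}2^{-i}S_{J+i}(R'') .
\]
Apply Proposition \ref{packing} to each child of $R$. We get
\[
S_J(R)\le C(\tau)N+C\tau\sup_{R''}\sum_{i\ge0}2^{-i}S_{J+i}(R'') .
\]
Let $\mathbf S_J$ be the supremum of $2^{-i/2}S_{J+i}(R)$ over all $i\ge0$ and all admissible $R$. It is finite, because Lemma \ref{count} gives $S_J(R)\le C2^{J/4}N$. The last inequality yields $\mathbf S_J\le C(\tau)N+C\tau\mathbf S_J$. Now fix $\tau$ small. We conclude that
\begin{align}\label{final}
S_J(R)\le CN\quad\text{for all }J\text{ and all admissible }R .
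\end{align}

\emph{The estimates on $A$.} By \eqref{final}, the singular cubes of side $2^{-j}$ in $R$ have volume at most $C16^{-j}N$. Then \eqref{level} gives $\|A\|_{L^{4,\infty}(R)}^4\le CN$. Since $dA=F-A\wedge A$, estimate \eqref{cz} gives the bound on $\nabla A$.

\emph{The singular set.} Since $F\in L^2$, we have $\kappa_2(x,r)\to0$ outside an $\mcl H^k$-null set $Z$. If $x\notin Z$, then no small cube containing $x$ is heavy. If arbitrarily small ones are regular, Lemma \ref{decay} gives $x\notin\Sigma$. So all small cubes containing a point of $\Sigma\setminus Z$ are singular. By \eqref{final}, $\mcl H^k(\Sigma\cap R)\le CN$.

The regions of Section \ref{packsec} do not depend on $J$. By \eqref{tops} and \eqref{final}, the sum of $r^k$ over all tops is finite. Hence $\mcl H^k$-almost every point of $\Sigma$ lies in only finitely many tops. Such a point lies in arbitrarily small cubes of a single region whose top has $w\le\nu$. Let $x$ and $x'$ be two such points for the same region, with projections $z$ and $z'$. At every dyadic scale $r>|z-z'|$, they lie over equal or touching good cubes. Step 1 of that section then gives $|x-x'|\le Cr$. So these points lie on a Lipschitz graph, and $\Sigma$ is rectifiable.

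Finally, let $\omega$ be smooth and $x\notin\Sigma$. By Lemma \ref{decay}, $A$ is bounded near $x$. Thus $\Sigma$ is closed. Bootstrapping $dA=F-A\wedge A$, $d^*A=0$ and $d\sigma=\sigma A-\omega\sigma$ shows that $\sigma$ is smooth near $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{mainest}, the $A_i$ are bounded in $L^{4,\infty}$ and the $\nabla A_i$ are bounded in $L^{2,\infty}$. Rellich's theorem and interpolation give the stated convergence. In particular $A_i\wedge A_i\to A\wedge A$ in $L^1$, which identifies the limit of the curvatures.
\end{proof}

We finish with the three examples that show sharpness.

First, if $G$ is nontrivial, then $\pi_3(G)\ne0$. Pull back a nontrivial bundle over $S^4$ to $S^4\times T^{m-4}$. A gauge with $A\in L^4$ would restrict to a $W^{1,4}$ section over almost every $S^4$. Such a section can be approximated by continuous ones, which is impossible.

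Second, pull back a nonflat connection on $T^m$ by $x\mapsto nx$. Its Yang--Mills energy is a constant times $n^4$. Summing over the $n^m$ cells shows that every gauge has $\int|A|^2\ge cn^2$. Hence $\|A\|^4_{L^{4,\infty}}\ge cn^4$.

Third, for $\operatorname{U}(1)$, take $\omega=\sqrt{-1}\,t^{1-m/2}\phi(x/t)$, where $\phi$ is a compactly supported one-form with $d\phi\neq0$. Its energy does not depend on $t$. Every gauge has $dA=F$, and pairing this with $F$ gives $\|A\|_{L^{4,\infty}}\ge ct^{1-m/4}$. This is unbounded as $t\to0$ when $m\ge5$.

\end{document}
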